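# Almost global Sobolev stability for quasilinear Klein–Gordon equations on every flat torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider quasilinear Hamiltonian Klein–Gordon equations on an arbitrary flat torus of any dimension. Let the mass lie outside a set of Hausdorff dimension zero, let $r$ be arbitrary and let $s$ be large. We prove that data of size $\varepsilon\ll1$ in $H^s$ give solutions of size $(1+o(1))\varepsilon$ in the same space for $|t|\le\varepsilon^{-r}$. In dimension $d\ge2$ this bound is new even for semilinear equations, and for quasilinear equations the existence time is also new. The theorem covers mass $1$ on $\mathbb R^d/\mathbb Z^d$, and it applies to the irrotational Euler–Poisson system.

## 1. Introduction

### Previous results

Call an equation *almost globally stable* if, for every $r$ and all large $s$, data of size $\varepsilon\ll1$ in $H^s$ give solutions that stay $O(\varepsilon)$ in $H^s$ for $|t|\le\varepsilon^{-r}$. For almost every mass, this is known for semilinear Klein–Gordon equations on the circle and on Zoll manifolds [BG, BDGS]. It is known for quasilinear ones on the circle and on spheres [D2]. The proofs use that the frequencies form well separated clusters.

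Bernier, Feola, Grébert and Iandoli [BFGI] single out two problems where separation fails: the beam equation on irrational tori, and the Klein–Gordon equation on $\mathbb T^d$ with $d\ge2$. They write that almost global stability there "is not reachable (at least up to now!)".

Bambusi, Feola and Montalto [BFM] have since solved the first problem. Their method needs superlinear dispersion, and they point out that it does not apply to the second. The best results I know for the second problem are the following.

* **Semilinear equations, same norm.** For a nonlinearity of order $k+1$, Delort [D1] reaches the time $\varepsilon^{-k(1+2/d)+}$, and Fang and Zhang [FZ] reach $\varepsilon^{-3k/2+}$. Feola, Grébert and Iandoli [FGI] reach $\varepsilon^{-10/3+}$ for $k=2$.
* **Semilinear equations, with loss of derivatives.** The time $\varepsilon^{-r}$ is reached by Bernier, Faou and Grébert [BFG] on $\mathbb T^d$, and by Bambusi, Bernier, Grébert and Imekraz [BBGI] on all compact manifolds. They control a norm much weaker than that of the data, and [BBGI] explicitly leaves the boundedness of the $H^s$ norm open. Feola and Massetti [FM] bound its growth polynomially under an extra smallness condition.
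* **Quasilinear equations.** Delort and Szeftel [DS] reach $\varepsilon^{-2}$ for quadratic nonlinearities. For cubic equations with quartic quasilinear part, [FGI] reaches $\varepsilon^{-3+}$ if $d=2$ and $\varepsilon^{-8/3+}$ if $d\ge3$. For related models on $\mathbb T^2$, see [Z] on Euler–Poisson and [FMM] on water waves.

This paper solves the second problem, including its quasilinear version.

### Results

Let $\mathbb T=\mathbb R^d/\Gamma$ be any flat torus, $d\ge1$, with normalized measure. Let $\mathcal Z$ be the dual lattice, so that $u=\sum_{j\in\mathcal Z}u_je^{ij\cdot x}$. For $m>0$ put
$$\omega(\xi)=\sqrt{|\xi|^2+m},\qquad \|u\|_s^2=\sum_j\omega(j)^{2s}|u_j|^2 .$$

Let $F(x,y)$ be real and smooth on $\mathbb T\times\mathbb R^{d+2}$, with $F=O(|y|^3)$ as $y\to0$. Consider
$$\partial_t\psi=\frac{\delta H}{\delta p},\quad \partial_tp=-\frac{\delta H}{\delta\psi},\qquad H=\int_{\mathbb T}\tfrac12\big(p^2+|\nabla\psi|^2+m\psi^2\big)+F(x,\psi,\nabla\psi,p)\,dx.\tag{1}$$
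If $F$ does not depend on $p$, this is $\psi_{tt}-\Delta\psi+m\psi=\operatorname{div}F_{\nabla\psi}-F_\psi$.

**Theorem 1.** *There is a set $\mathcal N_\Gamma\subset(0,\infty)$ of Hausdorff dimension zero with the following property. Let $m\notin\mathcal N_\Gamma$ and $r\in\mathbb N$. There are $s_*,\delta>0$ such that, for every $F$ and every $s\ge s_*$, if*
$$\varepsilon=\big(\|\psi(0)\|_{s+1}^2+\|p(0)\|_s^2\big)^{1/2}$$
*is small enough, then (1) has a unique solution in $C([-\varepsilon^{-r},\varepsilon^{-r}];H^{s+1}\times H^s)$. On this interval,*
$$\Big|\big(\|\psi(t)\|_{s+1}^2+\|p(t)\|_s^2\big)^{1/2}-\varepsilon\Big|\le\varepsilon^{1+\delta}.$$
*If $\Gamma=\mathbb Z^d$, then $\mathcal N_\Gamma$ contains no rational number.*

By scaling, one may instead fix $m=1$ as in [BFGI]. The theorem then holds for every shape of torus and every size outside a set of dimension zero.

The proof also handles nonlocal equations. The Euler–Poisson system for an electron fluid of density $1+\rho$ and velocity $\mathbf v$ is
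$$\partial_t\rho+\operatorname{div}((1+\rho)\mathbf v)=0,\qquad \partial_t\mathbf v+\mathbf v\cdot\nabla\mathbf v+\nabla h(\rho)=m\nabla\Delta^{-1}\rho.\tag{2}$$
Here the enthalpy $h$ is smooth, with $h(0)=0$ and $h'(0)=1$.

**Theorem 2.** *Let $m\notin\mathcal N_\Gamma$, $r\in\mathbb N$, and let $s$ be large enough. Suppose that $\rho(0)$ has mean zero, $\mathbf v(0)$ is a gradient, and $\varepsilon=\|(\rho,\mathbf v)(0)\|_s$ is small enough. Then the solution of (2) exists and satisfies $\|(\rho,\mathbf v)(t)\|_s\le C\varepsilon$ for $|t|\le\varepsilon^{-r}$.*

### Method

A wave of large frequency $\xi$ resonates with a low-frequency oscillation $e^{i(k\cdot x-\Omega t)}$ when $k\cdot\xi/|\xi|\approx\Omega$. The resonance pushes $\xi$ in the direction $k$. We do not try to remove these resonances. We show that chains of them move $\xi$ only by a small fraction of $|\xi|$, provided no intersection of the hyperplanes $\{\theta:k\cdot\theta=\Omega\}$ is nearly tangent to the unit sphere.

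This gives a weight $w(\xi)\approx|\xi|^{2s}$ that commutes *exactly* with all resonant interactions. The weight is also a smooth symbol, so commutators with it gain a full derivative. That gain lets us treat quasilinear terms.

The argument draws on several earlier ideas. The geometry is inspired by Nekhoroshev's resonant blocks [N] and Bourgain's chains [Bou]. Quadratic Diophantine conditions related to (B) below occur in the construction of quasi-periodic waves [BB, W]. Resonant pseudodifferential normal forms on tori appear in [BLM]. Energies built from formal series are used in [D2], and separate treatment of low and high modes in [BFG].

## 2. Admissible masses

Write $\mathcal Z_K=\{j\in\mathcal Z:|j|\le K\}$, and let $\Pi_K$ be the corresponding Fourier projector.

A *$(q,K)$-frequency* is a sum $\Omega=\sum_{i=1}^n\sigma_i\omega(j_i)$ with $0\le n\le q$, $\sigma_i=\pm1$ and $j_i\in\mathcal Z_K$. It is *separated* if some $\lambda\in\mathbb R$ satisfies
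$$\big||j_i|^2-\lambda\big|\ge K^{-q}\ \text{ for all } i,\qquad \sum_{|j_i|^2<\lambda}\sigma_i\neq0 .$$

Take linearly independent $k_1,\dots,k_n\in\mathcal Z_{qK}$ and $(q,K)$-frequencies $\Omega_1,\dots,\Omega_n$. The vector $v\in\operatorname{span}(k_a)$ with $k_a\cdot v=\Omega_a$ for all $a$ is called a *$(q,K)$-centre*. Thus $v=\sum\Omega_ak_a^*$, where $(k_a^*)$ is the dual basis in the span. We have
$$|k_a^*|=\Big|\bigwedge_{b\ne a}k_b\Big|\Big/\Big|\bigwedge_bk_b\Big|\le C_qK^{d-1},\tag{3}$$
because the denominator is the length of a nonzero vector of the lattice $\bigwedge^n\mathcal Z$.

**Definition.** The mass $m$ is *admissible* if for every $q$ there is $\tau$ such that, for all integers $K\ge2$:

* **(A)** $|\Omega|\ge K^{-\tau}$ for every separated $(q,K)$-frequency;
* **(B)** $\big|1-|v|^2\big|\ge K^{-\tau}$ for every $(q,K)$-centre.

Let $\mathcal N_\Gamma$ be the set of masses that are not admissible.

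**Lemma 3.** *$\mathcal N_\Gamma$ has Hausdorff dimension zero. If $\Gamma=\mathbb Z^d$, every rational $m>0$ is admissible.*

*Proof.* Fix $q$ and a compact interval $J\subset(0,\infty)$. In this proof $c$ denotes large constants depending only on $q,J,\Gamma$.

We claim that, for $\tau$ large, the $m\in J$ violating (A) or (B) at a given $K$ are covered by $K^c$ intervals of length $K^{c-\tau/c}$. This implies the first assertion, since $\sum_{K\ge2}K^{c+\alpha(c-\tau/c)}\to0$ as $\tau\to\infty$ for each $\alpha>0$. There are at most $K^c$ frequencies and centres, viewed as functions of $m$, so we may treat them one at a time.

*Condition (A).* Put $x_i=(|j_i|^2+m)^{-1}$. For $l\ge0$, the derivative $\partial_m^{l+1}\Omega$ is a nonzero constant times $\sum_i\sigma_ix_i^{l+1/2}$.

By separation there is a function on $[(K^2+m)^{-1},m^{-1}]$, with $C^q$ norm at most $K^c$, whose value at $x_i$ is $x_i^{-1/2}\mathbf 1_{|j_i|^2<\lambda}$. Interpolate it at the distinct $x_i$ by a polynomial $P$ of degree less than $q$. By Newton's formula the coefficients of $P$ are at most $K^c$, however close the nodes are. Hence
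$$1\le\Big|\sum_i\sigma_ix_i^{1/2}P(x_i)\Big|\le K^c\max_{1\le l\le q}|\partial_m^l\Omega| .$$

The derivatives of $\Omega$ of orders $1,\dots,q+1$ are uniformly bounded on $J$. So $J$ splits into $K^c$ intervals, on each of which $|\partial_m^l\Omega|\ge K^{-c}$ for one $l\in\{1,\dots,q\}$. On such an interval, $\{|\Omega|<K^{-\tau}\}$ has at most $2q+1$ components by Rolle's theorem. Taking an $l$-th finite difference shows that each has length at most $K^{c-\tau/q}$.

*Condition (B).* Write the centre as $v=\sum_{l=1}^{n'}v_l\sqrt{\lambda_l+m}$, where $n'\le dq$ and $0\le\lambda_l\le K^2$. Each $v_l$ is one of the vectors $\pm k_a^*$. The product
$$P(m)=\prod_{\epsilon\in\{\pm1\}^{n'}}\Big(1-\sum_{l,l'}\epsilon_l\epsilon_{l'}\,v_l\cdot v_{l'}\sqrt{\lambda_l+m}\sqrt{\lambda_{l'}+m}\Big)$$
is even in each square root. It is therefore a polynomial in $m$ of degree at most $2^{dq}$.

At $m=-K^2$ all the square roots are imaginary, and each factor equals $1+|\sum_l\epsilon_lv_l\sqrt{K^2-\lambda_l}|^2$. Thus $P(-K^2)\ge1$.

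On $J$, one factor is $1-|v|^2$ and the others are at most $K^c$ in modulus. So if (B) fails at $m$, then $|P(m)|\le K^{c-\tau}P(-K^2)$. Factoring $P$, we find a root $a\in\mathbb C$ with
$$|m-a|\le K^{(c-\tau)2^{-dq}}\big(K^2+m+|m-a|\big).$$
For large $\tau$ this gives $|m-a|\le K^{c-\tau/c}$, which proves the claim.

*The case $\Gamma=\mathbb Z^d$.* We use Mahler's theorem [M]. For each $n$ there is $c_n$ such that $|f(\pi)|\ge X^{-c_n}$ for every nonzero integer polynomial $f$ of degree at most $n$ whose coefficients are bounded by $X\ge2$. The same then holds with $\mu=m/(4\pi^2)$ in place of $\pi$.

Here $\omega(j)=2\pi\sqrt{n_j+\mu}$ with $n_j$ an integer. Up to sign, the numbers $4\pi^2v_l\cdot v_{l'}$ are entries of the inverse of an integer Gram matrix. So $P$ is a nonzero polynomial in $\mu$ with rational coefficients, whose numerators and common denominator are at most $K^c$. Hence $|P(m)|\ge K^{-c}$, and (B) follows.

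A separated frequency has the form $2\pi\sum_la_l\sqrt{n_l+\mu}$, a nonempty sum with distinct $n_l$ and nonzero integers $a_l$. The product of the sums $\sum_l\pm a_l\sqrt{n_l+\mu}$ over all signs is an integer polynomial in $\mu$ with coefficients at most $K^c$. It is nonzero, because the functions $\sqrt{n_l+\mu}$ have distinct singularities and so are linearly independent. Condition (A) follows in the same way. ∎

## 3. Reduction to an energy estimate

Let $b:\mathbb R^d\to\mathbb C^\nu$ satisfy $|\partial^\alpha b|\le C_\alpha\langle\xi\rangle^{1/2-|\alpha|}$. Put $B=b(D)$, where $D=-i\nabla$, and $Y(u)=Bu+\overline{Bu}$. Let $F=O(|y|^3)$ be real and smooth on $\mathbb T\times\mathbb R^\nu$, with gradient $F'$ and Hessian $F''$ in $y$. The Hamiltonian $H=\sum\omega(j)|u_j|^2+\int F(x,Y(u))\,dx$ generates the equation
$$i\partial_tu=\omega(D)u+B^*F'(x,Y(u)).\tag{4}$$

**Proposition 4.** *Let $m$ be admissible and let $R\ge2$ be an integer. There is $c_*=c_*(\Gamma,m,R)\ge1$ with the following property. For all $F,b$, all $s\ge4d+8$ and every sufficiently large integer $K$, there is a functional $\mathcal E$ such that smooth solutions of (4) with $\|u\|_s\le1$ satisfy*
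$$\big|\mathcal E(u)-\|u\|_s^2\big|\le C\big(K^{-1}+K^{c_*}\|u\|_s\big)\|u\|_s^2,$$
$$\Big|\frac d{dt}\mathcal E(u)\Big|\le CK^{c_*}\big(\|u\|_s^R+K^{-s/4}\big)\|u\|_s^2 .$$
*The constant $C$ does not depend on $K$ or $u$.*

It is essential that $c_*$ does not depend on $s$.

*Proof of Theorems 1 and 2.* Let $u$ be a smooth solution of (4) with $\|u(0)\|_s=\varepsilon$. Choose
$$R=r+1,\qquad K=\lceil\varepsilon^{-1/(2c_*)}\rceil,\qquad s\ge\max(8c_*R,\,4d+8).$$
Then $K^{-s/4}\le\varepsilon^R$. As long as $\|u\|_s\le2\varepsilon$ and $|t|\le\varepsilon^{-r}$, Proposition 4 gives
$$\big|\|u(t)\|_s^2-\varepsilon^2\big|\le C\varepsilon^2\big(\varepsilon^{1/(2c_*)}+|t|\varepsilon^{R-1/2}\big)\le C\varepsilon^{2+1/(2c_*)}.\tag{5}$$
By continuity, for small $\varepsilon$ this holds for all $|t|\le\varepsilon^{-r}$ in the interval of existence.

For (1), set $u=(\omega(D)^{1/2}\psi+i\omega(D)^{-1/2}p)/\sqrt2$. This gives (4) with
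$$b=2^{-1/2}\big(\omega^{-1/2},\ i\xi\omega^{-1/2},\ -i\omega^{1/2}\big),\qquad Y=(\psi,\nabla\psi,p).$$
Moreover $2\|u\|_{s+1/2}^2=\|\psi\|_{s+1}^2+\|p\|_s^2$.

For (2), the flow preserves the conditions $\int\rho=0$ and $\mathbf v=\nabla\phi$. Define $u$ as above from the mean-zero functions $\psi=|D|^{-1}\rho$ and $p=|D|\phi$. This gives (4) with $Y=(\rho,\mathbf v)$ and
$$b=2^{-1/2}\big(|\xi|\omega^{-1/2},\ \omega^{1/2}\xi/|\xi|\big),\qquad F=\tfrac12\rho|\mathbf v|^2+\int_0^\rho(h(y)-y)\,dy .$$
Here $b$ is cut off to vanish near $0$, without changing it on $\mathcal Z\setminus\{0\}$. The norms $\|u\|_{s+1/2}$ and $\|(\rho,\mathbf v)\|_s$ are equivalent.

Near zero, both systems are symmetrizable hyperbolic in the unknown $Y$, with a bounded linear nonlocal term in the case of (2). For (1), the equations for $(\nabla\psi,p)$ are symmetrized by the Hessian of the energy density in these variables.

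The classical local theory [Ka, Maj] therefore applies. Solutions in $H^s$, $s>d/2+1$, exist, are unique and depend continuously on the data. They continue, keeping any higher regularity, while $Y$ stays small in $C^1$.

Hence smooth solutions exist and satisfy (5) for $|t|\le\varepsilon^{-r}$. Approximation extends this to all data. Take $\delta=1/(4c_*)$. For Theorem 2, use $r+1$ in place of $r$ to absorb the equivalence constants. ∎

**Conventions.** The rest of the paper proves Proposition 4.

* Exponents $c$ depend only on $\Gamma,m,R$, and on the number of derivatives when a symbol is differentiated. They never depend on $s$.
* Constants $C$, and the threshold for $K$, may also depend on $s,F,b$.
* We assume $\|u\|_s\le1$, and we put $s_0=d+2$ and $\kappa=\|u\|_s^R+K^{-s/4}$.
* We use the standard product and composition (Moser) estimates in Sobolev spaces.

## 4. A weight that commutes with all resonances

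Let $\mathcal P$ be the set of pairs $(k,\Omega)$, where $k\in\mathcal Z_{RK}\setminus\{0\}$ and $\Omega$ is an $(R,K)$-frequency. By (3) and (B), we can fix an integer $c_0\ge1$ such that $Q=K^{c_0}\ge100$ has the following properties.

* $|k|\le Q$ for $(k,\Omega)\in\mathcal P$.
* There are at most $Q$ $(R,K)$-centres, and each satisfies $|1-|v|^2|\ge1/Q$.
* If $k_a\in\mathcal Z_{RK}$ are independent and $y$ is in their span, then $|y|\le Q\max_a|k_a\cdot y|$.

Set
$$\eta=Q^{-6d-2},\qquad M=K^3/\eta,\qquad N=M^3 .$$
These are powers of $K$ with exponents independent of $s$. Write $\hat\xi=\xi/|\xi|$. This map is $2$-Lipschitz on $\{|\xi|\ge1/2\}$.

A *chain* is a finite sequence $\xi_0,\xi_1,\dots$ in $\{1/2\le|\xi|\le2\}$ whose steps carry labels $(k_i,\Omega_i)\in\mathcal P$ such that
$$\xi_i-\xi_{i-1}\in\mathbb Rk_i,\qquad|\xi_i-\xi_{i-1}|\le\eta,\qquad|k_i\cdot\hat\xi-\Omega_i|\le\eta\ \text{ for }\xi=\xi_{i-1},\xi_i .$$
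Its *rank* is the dimension of the span of the $k_i$.

**Lemma 5.** *A chain of rank at most $n$ has diameter at most $Q^{6n}\eta$. In particular, every chain has diameter at most $Q^{-2}$.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. Put $\ell=Q^{6(n-1)}\eta$, so that $\eta\le\ell\le Q^{-8}$. It suffices to consider a chain of rank $n$ and diameter greater than $\ell$. Let $V$ be the span of its $k_i$, and let $y_i$ be the orthogonal projection of $\hat\xi_i$ on $V$.

Fix $i$. Grow a subchain from $\xi_i$, one neighbour at a time, until its diameter first exceeds $\ell$. Its diameter is then at most $2\ell$, and by induction its rank is $n$. So it has labels $(k_a,\Omega_a)$ whose vectors $k_a$ form a basis of $V$. They satisfy
$$|k_a\cdot y_i-\Omega_a|\le\eta+4Q\ell\le5Q\ell .$$
Hence $y_i$ is within $5Q^2\ell$ of a centre. This has two consequences.

First, since $|y_i|\le1$ and $15Q^2\ell\le1/(2Q)$, we get
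$$1-|y_i|^2\ge1/(2Q).$$

Second, since $|y_i-y_{i-1}|\le2\eta$, the polygonal path through the $y_i$ is covered by at most $Q$ balls of radius $6Q^2\ell$. The path is connected, so its diameter is at most $12Q^3\ell$.

The projection $\xi^\perp$ of $\xi_i$ on $V^\perp$ does not depend on $i$, and $|\xi^\perp|=|\xi_i|\sqrt{1-|y_i|^2}$. Therefore
$$\xi_i=\xi^\perp+|\xi^\perp|\,\frac{y_i}{\sqrt{1-|y_i|^2}} .$$
On the ball $\{1-|y|^2\ge1/(2Q)\}$, the map $y\mapsto y/\sqrt{1-|y|^2}$ is $(2Q)^{3/2}$-Lipschitz. So the chain has diameter at most $2(2Q)^{3/2}\cdot12Q^3\ell\le Q^6\ell$. ∎

Fix a smooth nondecreasing function $\varphi$ that equals $0$ on $(-\infty,2]$ and $1$ on $[3,\infty)$. Define the divisor
$$\phi_{k,\Omega}(\xi)=\omega(\xi+k)-\omega(\xi)-\Omega .$$

**Lemma 6.** *There is a real function $w\in C^\infty(\mathbb R^d)$ such that:*

1. *$w=0$ for $|\xi|\le M$, and $|\partial^\alpha w|\le C_\alpha K^{c|\alpha|}\langle\xi\rangle^{2s-|\alpha|}$;*
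2. *$|w(\xi)-\varphi(|\xi|/M)\,\omega(\xi)^{2s}|\le CK^{-1}\omega(\xi)^{2s}$;*
3. *$w(\xi+k)=w(\xi)$ whenever $(k,\Omega)\in\mathcal P$ and $|\phi_{k,\Omega}(\xi)|\le\eta/4$.*

*Proof.* Let $\mathcal U$ be the closed unit ball together with all points joined to it by a chain. This set is a countable union of compact sets. By Lemma 5 it lies in $\{|\xi|\le1+Q^{-2}\}$.

Let $\beta$ be the convolution of $1-\mathbf 1_{\mathcal U}$ with a standard mollifier of radius $\eta'=\eta/(8Q)$. Then $0\le\beta\le1$ and $|\partial^\alpha\beta|\le C_\alpha K^{c|\alpha|}$. Also $\beta=0$ for $|\xi|\le1-1/K$, and $\beta=1$ for $|\xi|\ge1+1/K$. We claim that
$$k\cdot\nabla\beta(\xi)=0\quad\text{if }(k,\Omega)\in\mathcal P\text{ and }|k\cdot\hat\xi-\Omega|\le\eta/2.\tag{6}$$
We may assume $3/4\le|\xi|\le3/2$. If $|\zeta|\le\eta'$ and $|tk|\le\eta'$, then $\xi-\zeta$ and $\xi-\zeta+tk$ form a one-step chain. So both points lie in $\mathcal U$, or neither does. Thus $\beta(\xi+tk)=\beta(\xi)$, which proves (6).

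Put $g(\lambda)=\varphi(\lambda/M)\lambda^{2s}$, so that $0\le g'\le C\lambda^{2s-1}$. Define
$$w(\xi)=\int_0^\infty\beta(\xi/\lambda)\,g'(\lambda)\,d\lambda .$$
Then $w(\xi)$ lies between $g(|\xi|/(1+1/K))$ and $g(|\xi|/(1-1/K))$. This and differentiation under the integral give properties 1 and 2. Since the condition in (6) depends only on $\hat\xi$, (6) also holds for $w$.

In property 3, both sides vanish if $|\xi|\le M/2$. Otherwise we use $\nabla\omega(\xi)=\hat\xi+O(|\xi|^{-2})$. For every $\xi'$ on the segment $[\xi,\xi+k]$ it gives
$$|k\cdot\hat\xi'-\Omega|\le|\phi_{k,\Omega}(\xi)|+CK^2/M\le\eta/2 .$$
So $w$ is constant on this segment. ∎

## 5. Low frequencies

Cut the finite set $\{|j|^2:j\in\mathcal Z_N\}$ at all gaps of length at least $2N^{-d-1}$. The resulting *clusters* have diameter at most $C/N$. For $j\in\mathcal Z_N$ put
$$\theta_j=\big(1-\varphi(|j'|/M)\big)\,\omega(j')^{2s},$$
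where $|j'|^2$ is the least element of the cluster of $|j|^2$. Put $\theta_j=0$ for $|j|>N$. Then $0\le\theta_j\le CM^{2s}$, and by Lemma 6,
$$\big|\theta_j+w(j)-\omega(j)^{2s}\big|\le CK^{-1}\omega(j)^{2s}\qquad(j\in\mathcal Z).\tag{7}$$

**Lemma 7.** *There is a functional $\mathcal E_{\rm lo}$ with*
$$\Big|\mathcal E_{\rm lo}-\sum_j\theta_j|u_j|^2\Big|\le CK^c\|u\|_s^3,\qquad\Big|\frac d{dt}\mathcal E_{\rm lo}\Big|\le CK^c\kappa\|u\|_s^2 .$$

*Proof.* In this proof $z=\Pi_Nu$. Write $z_j^{+}=z_j$ and $z_j^-=\bar z_j$. For polynomials in $(z,\bar z)$ put
$$X_G=-i\sum_j\big(\partial_{\bar z_j}G\,\partial_{z_j}-\partial_{z_j}G\,\partial_{\bar z_j}\big),\qquad\{G,\tilde G\}=X_G\tilde G .$$
Then $X_{\{G,\tilde G\}}=[X_G,X_{\tilde G}]$. Let $H^N=H_2+\dots+H_{R+1}$ be the Taylor polynomial of the restriction of $H$ to the range of $\Pi_N$.

*Norms.* For $\varsigma\in\{s_0,s\}$, let $|\cdot|_\varsigma$ denote the largest modulus of a coefficient of a polynomial, or of a polynomial vector field, in the coordinates $\omega(j)^\varsigma z_j^\pm$. There are $O(N^d)$ coordinates. In bounded degree we therefore have
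$$|XG|_\varsigma\le CN^c|X|_\varsigma|G|_\varsigma,\qquad|[X,\tilde X]|_\varsigma\le CN^c|X|_\varsigma|\tilde X|_\varsigma .$$
Also $|X_{H^N}|_\varsigma\le CN$, since $H^{\varsigma-1/2}$ is an algebra.

*Normal form.* A monomial $\mathbf z=\prod z_{j_i}^{\sigma_i}$ satisfies $\{H_2,\mathbf z\}=-i\Omega\mathbf z$, where $\Omega=\sum\sigma_i\omega(j_i)$. Call it *balanced* if its signs sum to zero in every cluster. Balanced monomials Poisson commute with $I_2=\sum\theta_j|z_j|^2$.

The frequency of an unbalanced monomial of degree at most $R+1$ is a separated $(R+d,N)$-frequency. So $|\Omega|\ge N^{-c}$ by (A).

Work modulo degree $R+2$. For $n=3,\dots,R+1$ in turn, choose $\chi_n$, homogeneous of degree $n$, so that $\{H_2,\chi_n\}$ is the unbalanced part of degree $n$ of the current Hamiltonian. Applying $\exp X_{\chi_n}$ removes that part.

Each coefficient of $X_G$ comes from a single monomial of $G$. So division by the frequencies costs at most $N^c$, and by induction $|X_{\chi_n}|_\varsigma\le CN^c$.

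Let $\Psi$ be the composition of these Lie algebra automorphisms, and let $I=\Psi^{-1}I_2$, truncated at degree $R+1$. Since $\Psi H^N$ is balanced, $\{H^N,I\}$ contains only degrees at least $R+2$. Moreover $I-I_2$ contains only degrees at least $3$, and
$$|I|_s\le CN^c,\qquad|I|_{s_0}\le CN^cM^{2s}.$$
Thus $\mathcal E_{\rm lo}=\operatorname{Re}I(z)$ satisfies the first estimate.

*Evolution.* We have $\dot z=X_{H^N}(z)+\mathsf e_1+\mathsf e_2$. Here $\mathsf e_1$ is the Taylor remainder, and
$$\mathsf e_2=-i\Pi_NB^*\big(F'(x,Y(u))-F'(x,Y(z))\big).$$
These errors satisfy
$$\|\mathsf e_1\|_s\le CN\|u\|_s^{R+1},\qquad\|\mathsf e_2\|_{s_0}\le C\|u-z\|_{s_0+1}\le CN^{s_0+1-s}\|u\|_s .$$
Use the bound on $|I|_s$ for $\{H^N,I\}$ and $\mathsf e_1$, and the bound on $|I|_{s_0}$ for $\mathsf e_2$. This gives
$$\Big|\frac d{dt}I(z)\Big|\le CN^c\big(\|u\|_s^R+M^{2s}N^{-s}\big)\|u\|_s^2 .$$
Finally, $M^{2s}N^{-s}=M^{-s}\le K^{-s}$. ∎

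## 6. High frequencies

By (7) and Lemma 7, Proposition 4 follows from the next lemma, with $\mathcal E=\mathcal E_{\rm lo}+\mathcal E_{\rm hi}$.

**Lemma 8.** *There is a functional $\mathcal E_{\rm hi}$ with*
$$\Big|\mathcal E_{\rm hi}-\sum_jw(j)|u_j|^2\Big|\le CK^c\|u\|_s^3,\qquad\Big|\frac d{dt}\mathcal E_{\rm hi}\Big|\le CK^c\kappa\|u\|_s^2 .$$

For an operator $P$, write $P=O_\mu(\gamma)$ if
$$\|P\|_{H^\varsigma\to H^{\varsigma-\mu}}\le C_\varsigma K^c\gamma$$
for all real $\varsigma$, with $c$ independent of $\varsigma$ and $s$. Fix a real cutoff $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$.

### 6.1. Paralinearization

Put $U=(u,\bar u)$ and $E=\operatorname{diag}(1,-1)$. Let $\mathbf B$ be the Fourier multiplier with $\nu\times2$ symbol $(b(\xi),\overline{b(-\xi)})$. Then $Y=\mathbf BU$, and (4) reads
$$i\partial_tU=E\omega(D)U+E\mathbf B^*F'(x,Y).$$

For a $\nu\times\nu$ matrix function $G(x)=\sum G_ke^{ik\cdot x}$, define
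$$T_G=\sum_ke^{ik\cdot x}G_k\,\vartheta\Big(\frac{10|k|}{\langle2D+k\rangle}\Big),\qquad\operatorname{Op}(G)=E\mathbf B^*T_G\mathbf B=\sum_ke^{ik\cdot x}g_k(D).$$
The symbols $g_k$ satisfy
$$|k|\le\langle\xi\rangle/4\ \text{ on }\operatorname{supp}g_k,\qquad|\partial^\alpha g_k|\le C_\alpha|G_k|\langle\xi\rangle^{1-|\alpha|}.\tag{8}$$
Hence $\operatorname{Op}(G)=O_1(\|G\|_{s_0})$. If $G$ is real and symmetric, then $T_G$ is self-adjoint.

Set
$$A=F''(x,Y),\qquad\mathcal L=E\omega(D)+\operatorname{Op}(A).$$
Then $\mathcal L^*E=E\mathcal L$. We need the following form of Bony's paralinearization [Bon]:
$$\partial_tU=-i\mathcal LU+f,\qquad\|(1-\Pi_K)f\|_s\le CK^{-s/4}\|u\|_s.\tag{9}$$

*Proof of (9).* Let $\sigma=s-\frac12$, $\lambda\ge K$ and $\Delta_\lambda=\Pi_{2\lambda}-\Pi_\lambda$. Split $Y=Y^\flat+Y^\sharp$, with $Y^\flat=\Pi_{\lambda^{3/4}}Y$. Then $\Delta_\lambda T_AY^\flat=0$, and Taylor's formula gives
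$$\Delta_\lambda\big(F'(x,Y)-T_AY\big)=\Delta_\lambda\Big(F'(x,Y^\flat)+(A-T_A)Y^\sharp+O(|Y^\sharp|^2)\Big).$$
Each of the three terms is at most $C\lambda^{d-3\sigma/2}\|u\|_s$ in $L^2$:

* For the first, use $\|F'(x,Y^\flat)\|_n\le C\|Y^\flat\|_n\le C\lambda^{3n/4}\|u\|_s$ with $n=6\sigma$.
* In the second, only the coefficients $A_k$ with $|k|\ge\lambda/11$ contribute. Their moduli sum to at most $C\lambda^{d-\sigma}$, and $\|Y^\sharp\|_0\le C\lambda^{-3\sigma/4}\|u\|_s$.
* For the third, use also $\|Y^\sharp\|_{L^\infty}\le C\lambda^{-3(\sigma-d)/4}$.

Thus $\|\Delta_\lambda f\|_s\le C\lambda^{d+5/4-s/2}\|u\|_s\le C\lambda^{-s/4}\|u\|_s$. Summing over $\lambda=2^lK$, $l\ge0$, gives (9). ∎

### 6.2. An exact symbolic calculus

From now on $z=\Pi_Ku$. A *term of degree $n$* is an expression $\mathbf z\,e^{ik\cdot x}a(D)$, where:

* $\mathbf z=z_{j_1}^{\sigma_1}\cdots z_{j_n}^{\sigma_n}$ with $j_i\in\mathcal Z_K$;
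* $k\in\mathcal Z_{nK}$;
* $a$ is a smooth scalar or $2\times2$ matrix function on $\mathbb R^d$.

Its *frequency* is $\Omega=\sum\sigma_i\omega(j_i)$.

For an integer $\mu$ independent of $s$, let $\mathcal A^\mu$ consist of the $K$-dependent sums of at most $CK^c$ terms, of degree at most $c$, with
$$|\partial^\alpha a|\le C_\alpha K^{c_\alpha}\langle\xi\rangle^{\mu-|\alpha|}.$$
Define $\mathcal H^\mu$ in the same way, with two changes: the order is $2s+\mu$, and symbols of terms of degree $n$ vanish for $|\xi|\le M-nK$. Thus $w(D)\in\mathcal H^0$.

**Lemma 9.**

1. *$\mathcal A^\mu\mathcal A^{\mu'}\subset\mathcal A^{\mu+\mu'}$, and both $\mathcal A^\mu\mathcal H^{\mu'}$ and $\mathcal H^{\mu'}\mathcal A^\mu$ lie in $\mathcal H^{\mu+\mu'}$. If one factor is scalar, the commutator lies in the corresponding class with index $\mu+\mu'-1$.*
2. *If $P\in\mathcal H^\mu$ contains only degrees at least $n$, then $P(z)=O_{2s+\mu}(\|u\|_s^n)$. For every $P\in\mathcal H^\mu$, the differential in $z$ satisfies $dP(z)\mathsf e=O_{2s+\mu}(\|\mathsf e\|_0)$.*
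3. *If $P\in\mathcal H^\mu$ is scalar, then $[\operatorname{Op}(G),P(z)]=O_{2s+\mu}(\|G\|_{s_0})$.*

*Proof.* We have the exact formula
$$e^{ik\cdot x}a(D)\,e^{ik'\cdot x}a'(D)=e^{i(k+k')\cdot x}a(D+k')\,a'(D).$$
If one factor is scalar, the commutator has symbol
$$\big(a(\xi+k')-a(\xi)\big)a'(\xi)-\big(a'(\xi+k)-a'(\xi)\big)a(\xi).\tag{10}$$
Each difference gains one order by the mean value formula.

Shifting a symbol of $\mathcal A^\mu$ by $O(K)$ costs a power of $K$ independent of $s$, by Peetre's inequality. Shifting a symbol of $\mathcal H^\mu$ by $O(K)$ costs only a constant, because it is supported in $\{|\xi|\ge M/2\}$ and $M\ge K^3$. The support condition is preserved because $|k|\le nK$ in degree $n$. This proves 1 and 2.

For 3, apply (10) to $g_k$ and a term of $P$ with wave number $k'$. By (8), the result vanishes unless $|k|+|k'|\le\langle\xi\rangle/2$. It is then bounded by $CK^c\langle k\rangle|G_k|\langle\xi\rangle^{2s+\mu}$. We conclude by summing, since $\sum\langle k\rangle|G_k|\le C\|G\|_{s_0}$. ∎

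Let $X(z)$ and $\hat A(z)$ be the Taylor polynomials of degree $R$, at $z=0$, of
$$-i\omega(D)z-i\Pi_KB^*F'(x,Y(z))\qquad\text{and}\qquad\Pi_KF''(x,Y(z)),$$
respectively. Put $L=E\omega(D)+\operatorname{Op}(\hat A)$. Then $L\in\mathcal A^1$, and its part of degree zero is $E\omega(D)$. Along a solution,
$$\dot z=X(z)+\mathsf e,\quad\|\mathsf e\|_0\le C\kappa;\qquad\mathcal L=L(z)+\mathcal G,\quad\mathcal G,\ \dot{\mathcal G}=O_1(\kappa).\tag{11}$$

To see this, note that $\|\dot u\|_{s-1}\le C\|u\|_s$. So $A$ and $\dot A$ are bounded in $H^{s-3/2}$, and
$$\|u-z\|_{s_0+1}+\|\dot u-\dot z\|_{s_0+1}\le CK^{s_0+2-s}\le CK^{-s/4}.$$
Now $\mathcal G=\operatorname{Op}(A-\hat A(z))$. The function $A-\hat A(z)$ is the sum of three pieces: $(1-\Pi_K)A$, the difference $\Pi_K\big(F''(x,Y(u))-F''(x,Y(z))\big)$, and a Taylor remainder. Each piece and its time derivative are $O(\kappa)$ in $H^{s_0}$. The bound on $\mathsf e$ is obtained in the same way.

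### 6.3. A formal symmetry of the linear flow

Let $\mathcal D$ be differentiation in $(z,\bar z)$ along $X$. It is a derivation that preserves $\mathcal A^\mu$ and $\mathcal H^\mu$. It multiplies a term of frequency $\Omega$ by $-i\Omega$, up to terms of higher degree. Put
$$\nabla_LS=\mathcal DS+i[L,S].$$
Write $\equiv$ for equality modulo terms of degree at least $R$. Exponential and Neumann series below are finite modulo such terms, and we truncate them.

**Lemma 10.** *There are scalar $P_0\in\mathcal H^0$ and $P_1\in\mathcal H^{-1}$, and a matrix $P_2\in\mathcal H^{-1}$, such that*
$$S=P_0+P_1L+P_2$$
*satisfies $\nabla_LS\equiv0$ and has degree-zero part $\operatorname{diag}(w(D),0)$.*

*Proof.* **Step 1: decoupling $u$ from $\bar u$.** Let $W\in\mathcal A^0$ have degree-zero part $1$, and put
$$L^W=WLW^{-1}+i(\mathcal DW)W^{-1}\in\mathcal A^1 .$$
Then $\nabla_{L^W}(WSW^{-1})\equiv W(\nabla_LS)W^{-1}$ for every $S$.

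Take $W=1+\chi$, with $\chi$ off-diagonal and of degree $n\ge1$. Lower degrees of $L$ are unchanged. In degree $n$, a term of $\chi$ with symbol $a$ subtracts from the same entry of $L$ the term with symbol $\phi^\pm a$, where
$$\phi^\pm=\pm\big(\omega(\xi+k)+\omega(\xi)\big)-\Omega .$$
The sign is $+$ for the upper entry and $-$ for the lower one.

Since $|\Omega|\le CK$, we have $|\phi^\pm|\ge|\xi|/2$ for $|\xi|\ge K^2/2$. Hence $(1-\vartheta(|\xi|/K^2))/\phi^\pm$ is a symbol of order $-1$. Multiplying the off-diagonal symbols of degree $n$ by it defines $\chi\in\mathcal A^0$.

Doing this for $n=1,\dots,R-1$ and composing, we obtain $W\in\mathcal A^0$ with
$$L^W\equiv\operatorname{diag}(h_+,h_-)+L^{\rm off}.$$
Here $h_\pm\in\mathcal A^1$ are scalar, with degree-zero parts $\pm\omega(D)$. The symbols of $L^{\rm off}$ are supported in $\{|\xi|\le K^2\}$. So the product of $L^{\rm off}$ with any element of $\mathcal H^\mu$, in either order, is zero.

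**Step 2: resonant normal form.** Let $h,\chi\in\mathcal A^1$ be scalar. Suppose that $h$ has degree-zero part $\omega(D)$ and that $\chi$ has degree $n\ge1$. Since $[\nabla_h,\operatorname{ad}\chi]=\operatorname{ad}(\nabla_h\chi)$, we have
$$e^{\operatorname{ad}\chi}\,\nabla_h\,e^{-\operatorname{ad}\chi}\equiv\nabla_{h'},\qquad h'=h+i\sum_{l\ge1}\frac1{l!}(\operatorname{ad}\chi)^{l-1}\nabla_h\chi .$$
By Lemma 9, $\operatorname{ad}\chi$ maps the scalar elements of each class into the same class. In particular $h'\in\mathcal A^1$.

Lower degrees of $h$ are unchanged. In degree $n$, a term of $\chi$ with symbol $a$ subtracts the term with symbol $\phi_{k,\Omega}\,a$. Define $\chi$ by multiplying the symbols of the degree-$n$ terms of $h$ by
$$\frac{1-\vartheta(4\phi_{k,\Omega}/\eta)}{\phi_{k,\Omega}} .$$
This factor is a symbol of order $0$ with bounds polynomial in $K$. Indeed, $\phi_{k,\Omega}=\int_0^1k\cdot\nabla\omega(\xi+tk)\,dt-\Omega$ is such a symbol, and $(1-\vartheta(t))/t$ is bounded with all its derivatives. So $\chi\in\mathcal A^1$.

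Start from $h_+$ and do this for $n=1,\dots,R-1$, with generators $\chi_n$. We arrive at $h^\natural\equiv\omega(D)+Z$, where the symbol of each term of $Z$ is supported in $\{|\phi_{k,\Omega}|\le\eta/4\}$.

Every term of $Z$ commutes with $w(D)$. This is trivial if $k=0$, and otherwise it is property 3 of Lemma 6. Thus $\nabla_{h^\natural}w(D)\equiv0$. Consequently
$$S_+=e^{-\operatorname{ad}\chi_1}\cdots e^{-\operatorname{ad}\chi_{R-1}}\,w(D)\in\mathcal H^0$$
satisfies $\nabla_{h_+}S_+\equiv0$. By Step 1, $\tilde S=W^{-1}\operatorname{diag}(S_+,0)\,W$ satisfies $\nabla_L\tilde S\equiv0$. Its degree-zero part is $\operatorname{diag}(w(D),0)$.

**Step 3: the form of $\tilde S$.** The element $h_+-h_-$ has degree-zero part $2\omega(D)$. A Neumann series therefore inverts it in $\mathcal A^{-1}$, modulo degree $R$. Put
$$P_1=S_+(h_+-h_-)^{-1},\qquad P_0=-P_1h_- .$$
Then $\operatorname{diag}(S_+,0)\equiv P_0+P_1L^W$. Since $L^WW\equiv WL+i\mathcal DW$, we get $\tilde S\equiv P_0+P_1L+P_2$ with
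$$P_2=W^{-1}\big([P_0,W]+[P_1,W]L+iP_1\mathcal DW\big).$$
As $P_0$ and $P_1$ are scalar, Lemma 9 gives $P_2\in\mathcal H^{-1}$. ∎

### 6.4. Proof of Lemma 8

In $S$ we replace the polynomial approximation $L$ by the true operator $\mathcal L$. This prevents any loss of derivatives. Define
$$\mathcal S=P_0(z)+P_1(z)\mathcal L+P_2(z)=S(z)+P_1(z)\mathcal G,\qquad\mathcal E_{\rm hi}=\operatorname{Re}\langle E\mathcal SU,U\rangle_{L^2}.$$
We have $\mathcal L-E\omega(D)=O_1(\|u\|_s)$. With Lemma 9, this gives
$$\mathcal S=\operatorname{diag}(w(D),0)+O_{2s}(\|u\|_s),$$
which proves the first estimate.

By (9) and the identity $\mathcal L^*E=E\mathcal L$,
$$\frac d{dt}\langle E\mathcal SU,U\rangle=\big\langle E(\dot{\mathcal S}+i[\mathcal L,\mathcal S])U,U\big\rangle+\langle E\mathcal Sf,U\rangle+\langle E\mathcal SU,f\rangle .$$
We have $\mathcal S=O_{2s}(1)$ and $\mathcal S\Pi_K=\Pi_K\mathcal S=0$. So by (9) the last two terms are at most $CK^{c-s/4}\|u\|_s^2$.

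It remains to show that $\dot{\mathcal S}+i[\mathcal L,\mathcal S]=O_{2s}(\kappa)$. Expand using (11). The two terms of order $2s+1$, namely $iP_1[\mathcal G,L]$ and $iP_1[L,\mathcal G]$, cancel. What remains is
$$\begin{aligned}\dot{\mathcal S}+i[\mathcal L,\mathcal S]={}&(\nabla_LS)(z)+dS(z)\mathsf e+\frac d{dt}(P_1\mathcal G)\\&+i\Big([\mathcal G,P_0]+[\mathcal G,P_1]L+[\mathcal G,P_2]+[\mathcal L,P_1]\mathcal G\Big).\end{aligned}$$

For the first term, Lemma 9 gives
$$\nabla_LS=\nabla_LP_0+(\nabla_LP_1)L+P_1\mathcal DL+\nabla_LP_2\in\mathcal H^0 .$$
By Lemma 10 it contains only degrees at least $R$. Hence $(\nabla_LS)(z)=O_{2s}(\|u\|_s^R)$.

The other terms are $O_{2s}(\kappa)$, by (11) and Lemma 9:

* For $dS(z)\mathsf e$, use $S\in\mathcal H^0$ and $\|\mathsf e\|_0\le C\kappa$.
* For $\frac d{dt}(P_1\mathcal G)$, $[\mathcal G,P_2]$ and $[\mathcal L,P_1]\mathcal G$, use that $P_1$, $\dot P_1$, $P_2$ and $[\mathcal L,P_1]$ are $O_{2s-1}(1)$, while $\mathcal G$ and $\dot{\mathcal G}$ are $O_1(\kappa)$.
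* Part 3 of Lemma 9 and the bound $\|A-\hat A(z)\|_{s_0}\le C\kappa$ give $[\mathcal G,P_0]=O_{2s}(\kappa)$ and $[\mathcal G,P_1]=O_{2s-1}(\kappa)$. Finally $L(z)=O_1(1)$ by (8).

This proves Lemma 8, and with it Proposition 4 and Theorems 1 and 2. ∎

## References

[BB] M. Berti, P. Bolle, *Sobolev quasi periodic solutions of multidimensional wave equations with a multiplicative potential*, arXiv:1202.2424.

[BBGI] D. Bambusi, J. Bernier, B. Grébert, R. Imekraz, *Almost global existence for Hamiltonian PDEs on compact manifolds*, arXiv:2502.17969.

[BDGS] D. Bambusi, J.-M. Delort, B. Grébert, J. Szeftel, *Almost global existence for Hamiltonian semilinear Klein–Gordon equations with small Cauchy data on Zoll manifolds*, Comm. Pure Appl. Math. 60 (2007).

[BFG] J. Bernier, E. Faou, B. Grébert, *Long time behavior of the solutions of NLW on the d-dimensional torus*, Forum Math. Sigma 8 (2020).

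[BFGI] J. Bernier, R. Feola, B. Grébert, F. Iandoli, *Long-time existence for semi-linear beam equations on irrational tori*, J. Dynam. Differential Equations 33 (2021).

[BFM] D. Bambusi, R. Feola, R. Montalto, *Almost global existence for some Hamiltonian PDEs with small Cauchy data on general tori*, arXiv:2208.00413.

[BG] D. Bambusi, B. Grébert, *Birkhoff normal form for partial differential equations with tame modulus*, Duke Math. J. 135 (2006).

[BLM] D. Bambusi, B. Langella, R. Montalto, *Growth of Sobolev norms for unbounded perturbations of the Schrödinger equation on flat tori*, J. Differential Equations 318 (2022).

[Bon] J.-M. Bony, *Calcul symbolique et propagation des singularités pour les équations aux dérivées partielles non linéaires*, Ann. Sci. École Norm. Sup. 14 (1981).

[Bou] J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Princeton, 2005.

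[D1] J.-M. Delort, *On long time existence for small solutions of semi-linear Klein–Gordon equations on the torus*, J. Anal. Math. 107 (2009).

[D2] J.-M. Delort, *A quasi-linear Birkhoff normal forms method*, Astérisque 341 (2012); *Quasi-linear perturbations of Hamiltonian Klein–Gordon equations on spheres*, Mem. Amer. Math. Soc. 234 (2015).

[DS] J.-M. Delort, J. Szeftel, *Long-time existence for small data nonlinear Klein–Gordon equations on tori and spheres*, Int. Math. Res. Not. (2004).

[FGI] R. Feola, B. Grébert, F. Iandoli, *Long time solutions for quasi-linear Hamiltonian perturbations of Schrödinger and Klein–Gordon equations on tori*, arXiv:2009.07553.

[FM] R. Feola, J. E. Massetti, *On the control of high Sobolev norms for the wave equation on $\mathbb T^d$ over exponentially long times*, arXiv:2606.15939.

[FMM] R. Feola, R. Montalto, F. Murgante, *Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves*, arXiv:2604.20968.

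[FZ] D. Fang, Q. Zhang, *Long-time existence for semi-linear Klein–Gordon equations on tori*, J. Differential Equations 249 (2010).

[Ka] T. Kato, *The Cauchy problem for quasi-linear symmetric hyperbolic systems*, Arch. Rational Mech. Anal. 58 (1975).

[M] K. Mahler, *Zur Approximation der Exponentialfunktion und des Logarithmus II*, J. Reine Angew. Math. 166 (1932); *On the approximation of π*, Indag. Math. 15 (1953).

[Maj] A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.

[N] N. N. Nekhoroshev, *An exponential estimate of the time of stability of nearly integrable Hamiltonian systems*, Russian Math. Surveys 32 (1977).

[W] W.-M. Wang, *Quasi-periodic solutions for nonlinear Klein–Gordon equations*, arXiv:1609.00309.

[Z] F. Zheng, *Long-term regularity of the periodic Euler–Poisson system for electrons in 2D*, arXiv:1802.04369.
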